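\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Vertex-transitive lattices in the building of $\PGL_n(\F_Q((t)))$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all $n\geq 21$ and all $Q$ we classify, up to commensurability, the discrete subgroups of $\PGL_n(\F_Q((t)))$ which are transitive on the vertices of the Bruhat--Tits building. Besides the family of Cartwright and Steger there are eight families, all coming from unitary groups. Two of them occur for odd $n$, five for even $n$, and one more only for $n\equiv 2\pmod 4$. The Cartwright--Steger lattices give all commensurability classes exactly when $Q=2$. For $n\geq 3$ and $Q\geq 3$ we also find explicit generators of a simply transitive lattice of unitary type.
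\end{abstract}

\section{Introduction}\label{s1}

Let $K$ be a non-archimedean local field, and let $X$ be the Bruhat--Tits building of $\PGL_n(K)$, where $n\geq 3$. We call a discrete subgroup of $\PGL_n(K)$ a {\em transitive lattice} if it is transitive on the vertices of $X$. When the action on the vertices is also free, the $1$-skeleton of $X$ is a Cayley graph of the lattice. Such lattices are rare, and one would like to have a list of them.

Discrete chamber-transitive groups on affine buildings were determined in \cite{KLT}. Groups which are simply transitive on the vertices were studied for $n=3$ in \cite{CMSZ}, and Cartwright and Steger \cite{CS} constructed such a group in $\PGL_n(\F_Q((t)))$ for all $n$ and $Q$. Their groups underlie the explicit Ramanujan complexes of \cite{LSV}. The lattices of \cite{CRT}, which are transitive on the vertices of each type, are commensurable with them. In characteristic zero, Mohammadi and Salehi Golsefidy \cite{MS} classified the maximal discrete vertex-transitive groups on buildings of dimension at least $4$. There are eleven families, and none in dimension greater than $7$. In positive characteristic we know of no classification in high dimension, and of no published examples there which do not come from the division algebras of \cite{CS}. Whether that construction has unitary counterparts in arbitrarily high rank was recently asked in \cite{DMZ}.

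Here we solve the classification problem up to commensurability for $K=\F_Q((t))$ and $n\geq 21$, with no restriction on the characteristic (Theorem~\ref{tmain}). Every transitive lattice comes from an algebraic group over a rational function field, and this group belongs to one of the nine families of Table~\ref{tab}. Conversely, for every $n\geq 3$ each group in the table gives a transitive lattice. The first family is that of Cartwright and Steger, and the other eight are unitary. As in \cite{MS}, we compare Prasad's volume formula with a bound for the index of an arithmetic group in its normalizer. In our case infinitely many groups survive this comparison, and it does not decide which of them are transitive. We decide this by means of the finite algebras spanned by vertex stabilizers. For one family the answer depends on $n$ modulo $4$. The completeness of the list for $n\leq 20$ is not treated, and neither are groups of automorphisms of $X$ outside $\PGL_n(K)$.

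Section~\ref{s2} collects what we need about arithmetic lattices and their covolumes. In Section~\ref{s3} we introduce the nine families and construct transitive lattices in them. Section~\ref{s4} shows that there are no others, and counts the commensurability classes in some cases. Section~\ref{s5} contains an elementary construction of simply transitive lattices of unitary type.

\section{Preliminaries about arithmetic lattices}\label{s2}

From now on $K=\F_Q((t))$ has characteristic $p$, and $m=\lfloor n/2\rfloor$. We write $X_0$ for the set of vertices of type $0$. Two lattices are called {\em commensurable} if they are commensurable in the usual sense after an automorphism of $\PGL_n(K)$ has been applied to one of them.

A {\em triple} $(k,v_0,G)$ consists of a global function field $k$, a place $v_0$ with $k_{v_0}\cong K$, and an anisotropic $k$-group $G$ which becomes $\SL_n$ over $k_{v_0}$. Let $\overline G$ be the adjoint group. We choose identifications so that $G(k)\subset\SL_n(K)$ and $\overline G(k)\subset\PGL_n(K)$. A family $P=(P_v)_{v\neq v_0}$ of parahoric subgroups $P_v\subset G(k_v)$ is {\em coherent} if its product is open in the group of adelic points away from $v_0$. For such $P$ set
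\[
\Lambda_P=G(k)\cap\prod_{v\neq v_0}P_v,\qquad
\Gamma_P=\{\gamma\in\overline G(k):\gamma\text{ normalizes every }P_v\}.
\]
The image $\overline\Lambda_P$ of $\Lambda_P$ is normal in $\Gamma_P$. Recall that $P_v$ is its own normalizer in $G(k_v)$. The arithmeticity and rigidity theorems, together with the compactness criterion, give the following.

\begin{theorem}\label{tarith}{\rm(\cite[Chapters I, VIII, IX]{Ma}, \cite{Ve}, \cite[\S1]{BP})}
Each $\Gamma_P$ is a cocompact lattice in $\PGL_n(K)$, and each cocompact lattice lies in some $\Gamma_P$. Two lattices $\Gamma_P$ are commensurable if and only if their triples are isomorphic.
\end{theorem}

We also use Harder's theorem that $H^1(k,G)=1$ for simply connected semisimple groups \cite{Ha}, and strong approximation: $G(k)$ is dense in the group of adelic points away from $v_0$ \cite{Pr1}.

Let $\F_q$ be the constant field of $k$, let $g$ be its genus, and put $q_v=q^{\deg v}$. Thus $Q=q_{v_0}$. We have $G=\SU(B,\sigma)$, where $B$ is an Azumaya algebra of degree $n$ over a quadratic \'etale $k$-algebra $\ell$, and $\sigma$ is a unitary involution \cite[\S26]{KMRT}. The nontrivial automorphism of $\ell/k$ is written $c\mapsto\bar c$. We call $\ell$ {\em inner} if $\ell=k\times k$, {\em constant} if $\ell=\F_{q^2}k$, and {\em geometric} otherwise. The ring $F$ of constants of $\ell$ is then $\F_q\times\F_q$, $\F_{q^2}$ and $\F_q$, respectively. Let $f$ be the degree of the discriminant of $\ell/k$.

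In the inner case $B=D\times D^{\mathrm{op}}$ and $G=\SL_1(D)$ for a division algebra $D$, and we put $r=1$. Otherwise $B=M_r(D)$ for a division algebra $D$ with a unitary involution, and $\sigma$ is adjoint to a hermitian form of rank $r$ over $D$.

If a place $v$ splits in $\ell$, the two local invariants of $B$ above $v$ are opposite. Let $d_v$ be their order, and let $R$ be the set of split places with $d_v>1$. The least common multiple of the $d_v$ is $n/r$. If $v$ does not split, then $B\otimes_kk_v=\mathrm{End}(V_v)$ for an $n$-dimensional hermitian space $V_v$ over $\ell_v=\ell\otimes_kk_v$. For even $n$ let $N$ be the set of non-split places at which $V_v$ is not hyperbolic. For odd $n$ put $N=\varnothing$.

The next lemma is standard. We include a proof which covers characteristic $2$.

\begin{lemma}\label{lforms}
Let $\ell$ be a field. Here $n=2$ is also allowed.
\begin{enumerate}[(i)]
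\item\label{lforms.1} Hermitian forms of a given positive rank over $D$ are classified by their determinant in $k^\times/\{c\bar c:c\in\ell^\times\}$, and every determinant occurs.
\item\label{lforms.2} $\SU(B,\sigma)$ is determined by $\ell$, $B$ and $N$. It is anisotropic if and only if either $r=1$, or $r=2$ and $N\neq\varnothing$.
\item\label{lforms.3} If $n$ is even and $|R|=1$, then $|N|\equiv r\pmod 2$. Every finite set of non-split places of this parity occurs as $N$ for some $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Harder's theorem shows that the rank and the determinant determine the form. By class field theory, a determinant is given by the set $S$ of places where it is not a norm, and $S$ can be any finite set of non-split places of even cardinality. By weak approximation, $D$ has a symmetric element which generates a separable extension $E/k$ of degree $\deg D$ in which all places of $S$ split completely. Choose $b\in E$ which fails to be a local norm from $E\ell$ at exactly one place above each $v\in S$, and nowhere else. Then the form $\langle b\rangle$ has the required determinant. This proves \eqref{lforms.1}.

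For even $n$ the determinant is determined by $N$. For odd $n$ it can be changed arbitrarily by scaling the form. By \eqref{lforms.1}, a form of rank at least $3$ contains a hyperbolic plane, and a form of rank $2$ is hyperbolic exactly when $N=\varnothing$. This gives \eqref{lforms.2}.

The discriminant algebra of $(B,\sigma)$ is central simple over $k$. It becomes Brauer equivalent to $B^{\otimes m}$ over $\ell$, and at a non-split place it is nontrivial exactly when $V_v$ is not hyperbolic \cite[(10.30), (10.35)]{KMRT}. Its invariant at the place of $R$, where $d_v=n/r$, is therefore $r/2$ modulo $\mathbb Z$. The invariants sum to zero, so $|N|\equiv r\pmod 2$. The rest of \eqref{lforms.3} follows from \eqref{lforms.1}.
\end{proof}

The {\em mass} of a coherent family $P$ is
\[
\m(P)=\sum_{x\in\Lambda_P\backslash X_0}\frac{1}{|(\Lambda_P)_x|}.
\]
Let $M_v$ be the group of rational points of the reductive quotient of $P_v$. Let $\mathcal M_v$ be the same group for a parahoric subgroup of maximal volume in the quasi-split inner form of $G$. Put $\lambda_v=\lambda(P_v)=|\mathcal M_v|_{p'}/|M_v|_{p'}$, where the subscript denotes the part prime to $p$. The Tamagawa number of $G$ is $1$ by \cite{GL}, so Prasad's formula takes the following form.

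\begin{theorem}\label{tmass}{\rm(\cite[Theorem 3.7]{Pr2})}
We have $\m(P)=\m_0\prod_{v\neq v_0}\lambda_v$, with
\[
\m_0=q^{(g-1)(n^2-1)+fs/2}\prod_{i=2}^nL_i(i).
\]
Here $s=(n-2)(n+1)/2$ for even $n$, and $s=(n-1)(n+2)/2$ for odd $n$. The function $L_i$ is $\zeta_k$ for even $i$ and $\zeta_\ell/\zeta_k$ for odd $i$, where $\zeta_{k\times k}=\zeta_k^2$.
\end{theorem}

Every Euler factor of $\prod_iL_i(i)$ is greater than $1$. Hence
\begin{equation}\label{em0}
\m_0>q^{(g-1)(n^2-1)+f(n^2-n-2)/4}.
\end{equation}
Suppose that $g=0$, and that $f=2$ if $\ell$ is geometric. Then $\ell$ has genus zero, and we substitute $\zeta_k(i)=q^{2i-1}/((q^i-1)(q^{i-1}-1))$ and the corresponding expression for $\zeta_\ell$. The result is
\begin{equation}\label{em1}
\frac1{\m_0}=
\begin{cases}
\frac{q^n-1}{q-1}\prod_{j=1}^{n-1}(q^j-1)^2,&\ell\text{ inner},\\[3pt]
\frac{q^n-(-1)^n}{q+1}\prod_{j=1}^{n-1}(q^{2j}-1),&\ell\text{ constant},\\[3pt]
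\prod_{j=1}^{2m}(q^j-1),&\ell\text{ geometric}.
\end{cases}
\end{equation}

If $P_v\subset P'_v$, then $\lambda(P_v)=[P'_v:P_v]\lambda(P_v')$. When $P_v$ is the stabilizer of a vertex, $\lambda_v$ can be read off from the tables of \cite[\S4]{Ti}, which are valid in every characteristic. We write $\binom nj_z$ for the Gaussian binomial coefficient.
\begin{itemize}
\item If $v$ splits, then $\lambda_v=\prod_{1\leq j\leq n,\ d_v\nmid j}(q_v^j-1)$.
\item Let $v$ be inert. After scaling the form, $P_v$ is the stabilizer of a lattice $L\subset V_v$ such that $L\subset L^\#$ and $L^\#/L$ is a vector space of dimension $j\leq n/2$ over the residue field. We call $j$ the {\em defect} of $L$. Then $\lambda_v=\big|\binom nj_{-q_v}\big|$, which increases with $j$. For even $n$, the defect is odd exactly when $v\in N$.
\item Let $v$ be ramified. For odd $n$ we have $\lambda_v=\binom mj_{q_v^2}$ with $0\leq j\leq m$. For even $n$ and $v\notin N$, either $M_v$ has type $C_m$ and $\lambda_v=1$, or it has type $D_j\times C_{m-j}$ with $2\leq j\leq m$ and $\lambda_v=\binom mj_{q_v^2}(q_v^j+1)$. For $v\in N$ there is one conjugacy class of vertices for each $j=1,\dots,m$. Here $M_v$ has type ${}^2D_j\times C_{m-j}$ and $\lambda_v=\binom mj_{q_v^2}(q_v^j-1)$.
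\end{itemize}
We call $P_v$ {\em optimal} if $\lambda_v$ is as small as possible, and $P$ optimal if all $P_v$ are. Put
\[
\omega_v=\frac{q_v^n-1}{q_v+1},\qquad\theta_v=q_v^m-1,\qquad
\omega=\frac{q^n-1}{q+1},\qquad\theta=q^m-1.
\]
The optimal value of $\lambda_v$ is $1$ for $v\notin R\cup N$. It is $\omega_v$ for an inert $v\in N$ (defect $1$), and $\theta_v$ for a ramified $v\in N$ (type ${}^2D_m$). Note that $\omega_v\geq\omega^{\deg v}$ and $\theta_v\geq\theta^{\deg v}$.

\section{Canonical triples and their lattices}\label{s3}

We say that a triple is {\em rational} if $g=0$ and one of the following holds:
\begin{itemize}
\item $\ell$ is inner and $R$ consists of two places of degree $1$;
\item $\ell$ is constant and $R$ consists of one place of degree $2$;
\item $\ell$ is geometric, $f=2$, and $R$ consists of one place of degree $1$.
\end{itemize}
In all three cases $d_v=n/r$ for $v\in R$. In the last case, for odd $q$ there are two ramified places of degree $1$ or one of degree $2$. For even $q$ there is a single ramified place, and it has degree $1$.

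A rational triple is called {\em canonical} if $\ell$, $n$, $r$ and $N$ are as in one of the rows of Table~\ref{tab}. By Lemma~\ref{lforms}, every choice of $\ell$, $R$, $N$ as in the table, of local invariants $\pm i/(n/r)$ with $i$ prime to $n/r$, and of a split place $v_0\notin R$ with $q_{v_0}=Q$, defines a unique canonical triple. Type $\I$ consists of the division algebras of Cartwright and Steger, with an arbitrary invariant and an arbitrary place $v_0$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lllcl|cc}
type&$\ell$&$n$&$r$&$N$&$1/\m(P)$&$C$\\\hline
$\I$&inner&any&1&$\varnothing$&$\frac{q^n-1}{q-1}$&$\F_q^\times$\\
$\II_0$&constant&odd&1&$\varnothing$&$\frac{q^n+1}{q+1}$&$\mu_{q+1}$\\
$\II_1$&constant&even&1&$\{a\}$&$1$&$\mu_{q+1}$\\
$\II_2$&constant&even&2&$\{a,b\}$&$q+1$&$\mu_{q+1}$\\
$\III_0$&geometric&odd&1&$\varnothing$&$1$&$\{\pm1\}$\\
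$\III_1$&geometric&even&1&$\{a\}$&$q+1$&$\{1\}$\\
$\III_2$&geometric&even&1&$\{\rho\}$, $\deg\rho=1$&$q^m+1$&$\{1\}$\\
&&&&$\{\rho\}$, $\deg\rho=2$&$1$&$\{\pm1\}$\\
$\III_3$&geometric&even&2&$\{\rho,\rho'\}$&$q^m+1$&$\{\pm1\}$\\
$\III_4$&geometric&$2\bmod 4$&2&$\{a,\rho\}$&$q+1$&$\{1\}$
\end{tabular}
\caption{Canonical triples. The places $a,b$ are inert of degree $1$. The places $\rho,\rho'$ are ramified, of degree $1$ unless stated otherwise. In the last two columns $P$ is optimal and $C$ is an auxiliary group of constants.}\label{tab}
\end{table}

For a rational triple, let $\m_1$ be the product of $\m_0$ and the optimal $\lambda_v$ for $v\in R$. By \eqref{em1}, for odd $n$ and for inner $\ell$ this is the mass given in the table. In the remaining cases
\begin{equation}\label{em2}
\begin{array}{c|cc}
1/\m_1&r=1&r=2\\\hline
\ell\text{ constant}&\omega&(q+1)\omega^2\\
\ell\text{ geometric}&(q+1)\omega&(q+1)\omega\theta
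\end{array}
\end{equation}
Multiplying $\m_1$ by $\omega_v$ or $\theta_v$ for each $v\in N$ gives the other masses in the table. The value in the last row is correct for all even $n$.

Until the end of this section we fix a canonical triple, with any $n\geq 3$, and an optimal family $P$. Let $U$ be the unitary group of $(B,\sigma)$, and let $T$ be the torus of elements of $\ell$ of norm $1$. Then $G$ is the kernel of $\Nrd:U\to T$. We regard $U(k)$ as a subgroup of $\mathrm{GL}_n(K)$ by means of a place $w_0$ of $\ell$ above $v_0$. Let $W_v$ be the normalizer of $P_v$ in $U(k_v)$, and put $W=U(k)\cap\prod_{v\neq v_0}W_v$. The image of $W$ in $\PGL_n(K)$ lies in $\Gamma_P$.

\begin{lemma}\label{lnorm}
\begin{enumerate}[(i)]
\item\label{lnorm.1} $\Nrd(W_v)$ contains $c/\bar c$ for every unit $c$ of $\ell_v$.
\item\label{lnorm.2} $\Nrd(W_v)=T(k_v)$ if $v$ is inert, if $v\in N$, if $v$ is ramified and $n$ is odd, or if $v\in R$ and $r=1$.
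\item\label{lnorm.3} If $y\in T(k)$ belongs to $\Nrd(W_v)$ for all $v\neq v_0$, then $y\in\Nrd(W)$.
\item\label{lnorm.4} $C\subset\Nrd(W)$, and $W$ contains an element which shifts the types of the vertices of $X$ by $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For split $v$ the group $W_v$ contains the units of a maximal order, which gives \eqref{lnorm.1}. For non-split $v$, take a Witt decomposition of $V_v$ whose apartment contains the vertex of $P_v$. The element $\mathrm{diag}(c,1,\dots,1,\bar c^{-1})$ fixes this apartment pointwise and has determinant $c/\bar c$.

For inert $v$, every element of $T(k_v)$ is $c/\bar c$ for a unit $c$. For ramified $v\in N$, all optimal parahoric subgroups are conjugate in $G(k_v)$, so $U(k_v)=G(k_v)W_v$. For ramified $v$ and odd $n$, we write $y\in T(k_v)$ as $\Nrd(y)\cdot c/\bar c$, where $y$ is regarded as a scalar and $c=y^{-m}$. If $v\in R$ and $r=1$, then $P_v=G(k_v)$. This proves \eqref{lnorm.2}.

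By Harder's theorem, $y=\Nrd(u)$ for some $u\in U(k)$. Choose $u_v\in W_v$ of reduced norm $y$, with $u_v=u$ for almost all $v$. Strong approximation gives $h\in G(k)$ with $h\in P_vu_vu^{-1}$ for all $v\neq v_0$. Then $hu\in W$, which proves \eqref{lnorm.3}.

At an unramified place every element of $C$ has the form $c/\bar c$ with $c$ a unit. If $C\neq\{1\}$, then all ramified places are covered by \eqref{lnorm.2}. Hence $C\subset\Nrd(W)$. Finally, choose a place $w_1$ of $\ell$ of degree $1$ over the constants of $\ell$. We take it above a place of $R$ if $r=1$, and above a place of $N$ if $r=2$. In the inner case we take it on the same component as $w_0$. As $\ell$ has genus zero, some $c\in\ell^\times$ has divisor $w_0-(\deg w_0)w_1$. By \eqref{lnorm.1}--\eqref{lnorm.3} we have $c/\bar c\in\Nrd(W)$, and $w_0(c/\bar c)=1$.
\end{proof}

Put $\Lambda^+=\{u\in W:\Nrd(u)\in C\}$. This group preserves types and contains $\Lambda_P$ with index $|C|$. Therefore
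\begin{equation}\label{eplus}
\sum_{x\in\Lambda^+\backslash X_0}\frac1{|\Lambda^+_x|}=\frac{\m(P)}{|C|}.
\end{equation}
So $\Lambda^+$ is transitive on $X_0$ as soon as one stabilizer has order at most $|C|/\m(P)$. Fix $x\in X_0$, put $H=\Lambda_x^+$, and let $A$ be the $F$-span of $H$ in $B$. In the inner case we let $A$ be the $\F_q$-span of $H$ in $D$ instead. It is then a finite subfield of $D$, so its degree over $\F_q$ divides $n$.

\begin{lemma}\label{lalg}
Let $\ell$ be a field.
\begin{enumerate}[(i)]
\item\label{lalg.1} $A$ is a finite semisimple algebra whose simple factors are $\sigma$-stable.
\item\label{lalg.2} Either $A$ is a field whose degree over $F$ divides $n$, or $r=2$ and $A$ is $E_1\times E_2$ or $M_2(E_1)$, where the $E_i$ are fields whose degrees over $F$ divide $m$.
\item\label{lalg.3} Every inert place $a\in N$ gives an $F$-algebra homomorphism $\psi_a:A\to\F_{q^2}$. In particular, if there is such a place, then $A\neq M_2(E_1)$.
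\end{enumerate}
\end{lemma}

\begin{proof}
$A$ is finite, and it is $\sigma$-stable because $\sigma(h)=h^{-1}$ for $h\in H$. Since $G$ is anisotropic, $\sigma(z)z\neq0$ for every nonzero $z\in B$. Applied to an element of the last nonzero power of the radical, this shows that the radical of $A$ is zero. Applied to a primitive central idempotent $e$, it shows that $\sigma(e)=e$. This proves \eqref{lalg.1}.

The algebra $B$ contains at most $r$ pairwise orthogonal nonzero idempotents, and $eBe\cong D$ for a primitive idempotent $e$. Moreover, $E\otimes_F\ell$ is a field for every finite field $E\supset F$. These facts give \eqref{lalg.2}.

The group $W_a$ preserves the lattice $L$ of defect $1$ which defines $P_a$. Hence $A$ acts on $L^\#/L$, which is a line over $\F_{q^2}$. This action is $\psi_a$.
\end{proof}

\begin{proposition}\label{pexist}
For every $n\geq3$ and every canonical triple there is an optimal family $P$ such that $\Gamma_P$ is a transitive lattice.
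\end{proposition}

\begin{proof}
By \eqref{eplus} and Lemma~\ref{lnorm}\eqref{lnorm.4}, it suffices to obtain $|H|\leq|C|/\m(P)$. If $E$ is a $\sigma$-stable finite field, then the group $\{z\in E:\sigma(z)z=1\}$ is $\{\pm1\}$ when $\sigma$ is trivial on $E$, and has order $\sqrt{|E|}+1$ otherwise. We apply this to the factors of $A$.

{\em Case 1: $r=1$, except for type $\III_2$ with $\deg\rho=2$.} Here $A$ is a field. In type $\I$ we get $|H|\leq q^n-1$, and in type $\II_0$ we get $|H|\leq q^n+1$. In types $\II_1$ and $\III_1$ the map $\psi_a$ embeds $A$ in $\F_{q^2}$, so $|H|\leq q+1$. In type $\III_0$ the degree of $A$ over $\F_q$ is odd, so $H\subset\{\pm1\}$. In type $\III_2$ we get $|H|\leq q^m+1$. These are the required bounds.

{\em Case 2: type $\III_2$ with $\deg\rho=2$.} Now $q$ is odd, and we have to show that $\sigma$ is trivial on the field $A$. The group $W_\rho$ is the stabilizer of a self-dual lattice $L\subset V_\rho$. The reduction $\overline L$ is a non-split quadratic space over $\F_{q^2}$. Since $B$ is free over the field $A\otimes_{\F_q}\ell$, the space $V_\rho$ is free over $A\otimes_{\F_q}\ell_\rho$. Hence $\overline L$ is free over $A'=A\otimes_{\F_q}\F_{q^2}$.

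Suppose that $\sigma$ is nontrivial on $A$. The bilinear form on $\overline L$ is then the trace of a nondegenerate hermitian form over $(A',\sigma\otimes1)$. Here $A'$ is a quadratic \'etale extension of a product of finite fields, so all such forms on a given free module are isometric. Thus $\overline L$ is obtained by extension of scalars from a quadratic space over $\F_q$. Its discriminant is therefore a square in $\F_{q^2}$, so $\overline L$ is split. This is a contradiction.

{\em Case 3: type $\III_3$.} Again $q$ is odd, and we need $|H|\leq2(q^m+1)$. If $A$ is a field, then $|H|\leq q^m+1$. If $A=E_1\times E_2$, then $|H|\leq(q^{m/2}+1)^2\leq2(q^m+1)$. If $A=M_2(E_1)$, then $\sigma|_A$, being anisotropic, is adjoint to an anisotropic binary quadratic form. Its orthogonal group has order $2(|E_1|+1)\leq2(q^m+1)$.

{\em Case 4: type $\III_4$.} If $A$ is a field, then it embeds in $\F_{q^2}$ and $|H|\leq q+1$. Otherwise $A=E_1\times E_2$. As $m$ is odd, $\sigma$ is trivial on both factors. Hence $H\subset\{\pm1\}^2$, and this group has order at most $q+1$ in every characteristic.

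{\em Case 5: type $\II_2$.} We need $|H|\leq(q+1)^2$. This holds if $A$ is a field. It also holds if $A=E_1\times E_2$ and $\psi_a$, $\psi_b$ factor through different factors, since then $E_1=E_2=\F_{q^2}$. So let $e_i$ be the identity of $E_i$ and assume that $\psi_a(e_2)=\psi_b(e_2)=0$. At each inert place $v$, the lattice $L_v$ defining $P_v$ is the orthogonal sum of $e_1L_v$ and $e_2L_v$, and $e_2L_v$ is self-dual. If $m$ were even, all the spaces $e_2V_v$ would be hyperbolic. This contradicts Lemma~\ref{lforms}\eqref{lforms.3} for the division algebra $e_2Be_2$.

So $m$ is odd, and we change $P$ at the place $b$. Multiply the form on $V_b$ by a uniformizer. This changes the parity of the valuation of the determinant of both $e_1V_b$ and $e_2V_b$. For the new form, $e_1V_b$ has a self-dual lattice and $e_2V_b$ has a lattice of defect $1$. Replace $L_b$ by their sum. The resulting family is again optimal.

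Take $\zeta\in\mu_{q+1}$ with $\zeta\neq1$. The unitary element $e_1+\zeta e_2$ preserves the new lattice, and its reduced norm is $\zeta^m\in C$. Being a unit of $A$, it also preserves all the local lattices and maximal orders which are preserved by $H$. It therefore lies in the new stabilizer of $x$. The span of this stabilizer contains $e_1$ and $e_2$, so it is a product of two fields by Lemma~\ref{lalg}. Now $\psi_a(e_1)=\psi_b(e_2)=1$, and the previous argument applies.
\end{proof}

\section{The main results}\label{s4}

Let $(k,v_0,G)$ now be an arbitrary triple, and $P$ an arbitrary coherent family. Put $\kappa_v=1$ if $v$ is ramified or $P_v$ is hyperspecial. For the remaining places put $\kappa_v=n$ if $v$ splits, and $\kappa_v=2$ if $v$ is inert. Let $\Gamma_P^0$ be the type-preserving subgroup of $\Gamma_P$. We begin with a variant of the index estimate of Borel and Prasad \cite[\S\S2, 5]{BP}. By $\Pic(\ell)$ we mean the divisor class group, which is $\Pic(k)^2$ in the inner case.

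\begin{lemma}\label{lindex}
The group $\Gamma_P^0/\overline\Lambda_P$ is finite abelian, and its exponent divides $n$. If $\Gamma_P$ is transitive, then
\begin{equation}\label{eindex}
\m_0\prod_{v\neq v_0}\frac{\lambda_v}{\kappa_v}\leq2\,|\Pic(\ell)[n]|\leq2n^{4g+f}.
\end{equation}
\end{lemma}

\begin{proof}
An element of $\overline G(k)$ is represented by some $b\in B^\times$, unique up to $\ell^\times$, with $\mu=\sigma(b)b\in k^\times$. Put $z=\Nrd(b)$. The pair $(\mu,z)$ defines a homomorphism from $\overline G(k)$ to
\[
\Delta=\{(\mu,z)\in k^\times\times\ell^\times:z\bar z=\mu^n\}\big/\{(c\bar c,c^n):c\in\ell^\times\},
\]
whose kernel is the image of $G(k)$. Hence $\Gamma_P^0/\overline\Lambda_P$ embeds in $\Delta$. The exponent of $\Delta$ divides $n$, because $(\mu,z)^n=(z\bar z,z^n)$.

Call $(\mu,z)$ {\em flat} at $v$ if $\mu/(c_v\bar c_v)$ and $z/c_v^n$ are units for some $c_v\in\ell_v^\times$. At a ramified place this always holds. At an inert place it means that $v(\mu)$ is even. At a split place it means that $n$ divides $w(z)$, for a place $w$ above $v$. Elements of $\Gamma_P^0$ are flat at $v_0$. They are also flat wherever $P_v$ is hyperspecial, since there $b$ is a scalar multiple of a unit of a maximal order. So the elements which are flat everywhere form a subgroup of index at most $\prod\kappa_v$.

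For an everywhere flat pair, the $c_v$ define a divisor $\mathfrak c$ of $\ell$ with $n\mathfrak c=\mathrm{div}\,z$ and with norm $\mathrm{div}\,\mu$. Its class lies in $\Pic(\ell)[n]$. If this class is trivial, then $(\mu,z)$ is equivalent to a pair of constants. There are at most $2|F^\times|$ constant pairs with $z\bar z=\mu^n$. The kernel of the map $c\mapsto(c\bar c,c^n)$ on $F^\times$ is the center $Z$ of $G(k)$. So the constant pairs give at most $2|Z|$ elements of $\Delta$, and
\[
[\Gamma_P^0:\overline\Lambda_P]\leq2\,|Z|\,|\Pic(\ell)[n]|\prod\kappa_v.
\]
If $\Gamma_P$ is transitive, then $\Gamma^0_P$ is transitive on $X_0$. Since $\overline\Lambda_P=\Lambda_P/Z$, we get $|Z|\,\m(P)=[\Gamma_P^0:\overline\Lambda_P]/|(\Gamma_P^0)_x|$ for $x\in X_0$. This proves the first inequality in \eqref{eindex}. The second follows from the Hurwitz formula, as a curve of genus $g'$ has at most $n^{2g'}$ divisor classes killed by $n$.
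\end{proof}

\begin{lemma}\label{llocal}
Let $n\geq21$.
\begin{enumerate}[(i)]
\item\label{llocal.1} If $v\notin R$ is unramified and $P_v$ is not hyperspecial, then $\lambda_v\geq\omega_v>n$. Hence $\lambda_v\geq\kappa_v$ for all $v\notin R$.
\item\label{llocal.2} If $v\in R$, then $\lambda_v\geq\frac14q_v^{n^2(1-1/d_v)/2}$.
\item\label{llocal.3} Let $n$ be even, and let $v$ be non-split or satisfy $d_v=m$. If $P_v$ is not optimal, then $\lambda_v$ is at least $(q^m+1)/(q+1)$ times the optimal value.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_v'\supset P_v$ be the stabilizer of a vertex. If $P_v\neq P'_v$, then $[P'_v:P_v]$ is the index of a proper parabolic subgroup in the reductive quotient of $P_v'$. If that quotient is almost simple over the residue field modulo its center, with absolute semisimple rank $e$, then the index is at least $q_v^e$. Indeed, the unipotent radical has dimension at least $e$.

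For \eqref{llocal.1}, if $P'_v$ is hyperspecial this gives $\lambda_v\geq q_v^{n-1}>\omega_v$. Otherwise $v$ is inert, the defect is positive, and $\lambda(P'_v)\geq\big|\binom n1_{-q_v}\big|\geq\omega_v$.

For \eqref{llocal.2}, the integers $j\leq n$ not divisible by $d_v$ sum to $n^2(1-1/d_v)/2$, and $\prod_{j\geq1}(1-2^{-j})>1/4$.

For \eqref{llocal.3}, if $P'_v$ is optimal then $e\geq m$, and the ratio is at least $q_v^m$. Otherwise we use the list in Section~\ref{s2}. At a non-split $v\notin N$ we have $\lambda(P_v')\geq q_v^m$. At an inert $v\in N$ the ratio is at least $\big|\binom n2_{-q_v}\big|/\omega_v=(q_v^{n-1}+1)/(q_v^2-1)\geq q_v^m$. At a ramified $v\in N$ we have $j<m$, so $\lambda(P'_v)\geq\binom m1_{q_v^2}(q_v-1)=\omega_v$. The ratio is then at least $\omega_v/\theta_v=(q_v^m+1)/(q_v+1)$.
\end{proof}

\begin{proposition}\label{prational}
If $n\geq21$ and $\Gamma_P$ is transitive, then the triple is rational.
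\end{proposition}

\begin{proof}
List the numbers $d_v$ for $v\in R$, each one $\deg v$ times, as $d_1\leq\dots\leq d_h$. Put
\[
\Sigma=\sum_{i=1}^h\Big(1-\frac1{d_i}\Big),\qquad\varepsilon=2g-2+\frac f2+\Sigma.
\]
From \eqref{em0}, \eqref{eindex} and Lemma~\ref{llocal} we obtain, taking logarithms to the base $2$ and using $q\geq2$,
\[
(g-1)(n^2-1)+\frac{f(n^2-n-2)}4+\frac{n^2}2\Sigma\leq1+(4g+f)\log n+|R|(2+\log n).
\]
Since $|R|\leq2\Sigma$, this gives
\[
\frac{n^2}2\varepsilon\leq2g\Big(\frac12+2\log n\Big)+\frac f2\Big(\frac n2+1+2\log n\Big)+\Sigma\,(4+2\log n).
\]
For $n\geq21$ each of the three brackets is at most $n$. Hence $n^2\varepsilon/2\leq n(\varepsilon+2)$, and so
\[
\varepsilon\leq\frac4{n-2}<\frac14.
\]

The least common multiple of the $d_i$ is $n/r\geq11$. So $h\geq1$ and $\Sigma\geq1/2$, which forces $g=0$. Moreover, either $d_h\geq5$, or both $3$ and $4$ occur among the $d_i$. Hence
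\begin{equation}\label{esig}
\Sigma\geq\frac{13}{10}+\frac{h-2}2\qquad\text{if }h\geq2.
\end{equation}

If $\ell$ is geometric, then $f$ is positive and even by the Hurwitz formula. Now $\varepsilon<1/4$ and \eqref{esig} give $f=2$ and $h=1$.

In the other cases $f=0$, and \eqref{esig} gives $h\leq3$. If $\ell$ is constant, then split places have even degree, so $R$ is a single place of degree $2$.

If $\ell$ is inner, then the invariants of $D$ sum to zero. So $|R|\geq2$, and each $d_i$ divides the least common multiple of the others. Suppose that $h=3$. Then $d_1d_2\geq n\geq21$ and $\varepsilon\geq1-1/d_1-2/d_2$. For $d_1=2$, $3$, $4$ and $d_1\geq5$ we have $d_2\geq11$, $7$, $6$ and $5$, respectively. In each case $\varepsilon>1/4$, which is impossible. Hence $h=2$.
\end{proof}

\begin{proposition}\label{pcanon}
If $n\geq21$ and $\Gamma_P$ is transitive, then the triple is canonical.
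\end{proposition}

\begin{proof}
By Proposition~\ref{prational} and Lemma~\ref{lforms}\eqref{lforms.2}, we may assume that $\ell$ is a field and $n$ is even. Then $m\geq11$ and $R=\{v_1\}$ for a single place $v_1$. Also $\Pic(\ell)[n]$ is trivial, so the left-hand side of \eqref{eindex} is at most $2$. For $m\geq11$ we have $(q^m-1)/(q+1)^2>16m$; the extreme case is $q=2$, $m=11$. Consequently
\begin{equation}\label{ebig}
\theta>8n(q+1)^2\qquad\text{and}\qquad\omega>8n(q+1)\theta.
\end{equation}

{\em Step 1: the set $N$.} Let $\alpha$ be the total degree of the inert places in $N$, and $\beta\leq2$ the total degree of the ramified ones. By \eqref{eindex} and Lemma~\ref{llocal}\eqref{llocal.1},
\[
\m_1(\omega/2)^\alpha\theta^\beta\leq2n.
\]
We compare this with \eqref{em2} and \eqref{ebig}. If $\ell$ is constant, we get $\alpha\leq r$. If $\ell$ is geometric, we get $\alpha\leq1$, and $\alpha=1$ forces $\beta\leq r-1$. By Lemma~\ref{lforms}, the set $N$ is nonempty and $|N|\equiv r\pmod2$. The remaining possibilities are exactly those of Table~\ref{tab}, except that in type $\III_4$ we have not yet restricted $n$.

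For the rest of the proof suppose that $\ell$ is geometric, $r=2$, $N=\{a,\rho\}$, and $m$ is even. We derive a contradiction.

{\em Step 2: $P$ is optimal.} For an optimal family the left-hand side of \eqref{eindex} equals $1/(2n(q+1))$. Passing to a non-optimal $P_v$ multiplies it by at least $(q^m+1)/(q+1)$. For $v\in R\cup N$ and for ramified $v$ this is Lemma~\ref{llocal}\eqref{llocal.3}. For the other places it follows from Lemma~\ref{llocal}\eqref{llocal.1}, since $\omega/n\geq(q^m+1)/(q+1)$. By \eqref{ebig} the result would exceed $2$. So $P$ is optimal and $\m(P)=1/(q+1)$.

By Zsigmondy's theorem \cite{Zs} there is a prime $\pi$ modulo which $q$ has order exactly $m$. Then $\pi$ divides $q^{m/2}+1$. As $\pi$ is odd and greater than $m$, and $m>2$, it divides neither $n$ nor $q+1$.

{\em Step 3: $\Lambda_P$ has no element of order $\pi$.} The transitive group $\Gamma_P$ normalizes $\overline\Lambda_P$, so all vertex stabilizers in $\Lambda_P$ have the same order. Since $\m(P)=1/(q+1)$, this order is $h(q+1)$, where $h$ is the number of orbits of $\Lambda_P$ on $X_0$. The group $\Gamma^0_P/\overline\Lambda_P$ permutes these orbits transitively. By Lemma~\ref{lindex}, every prime divisor of $h$ divides $n$. So no vertex stabilizer has order divisible by $\pi$. Every element of finite order in $\SL_n(K)$ fixes a vertex, and the claim follows.

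{\em Step 4: $\Lambda_P$ has an element of order $\pi$.} Let $V$ be the hermitian space of rank $2$ over $D$ which defines $G$. By Lemma~\ref{lforms} we can write $V=V'\perp V''$ with summands of rank $1$, in such a way that $V''$ is non-hyperbolic at $\rho$ and at no other non-split place. Then $V'$ is non-hyperbolic at $a$ and at no other non-split place. The subgroup $G''=\SU(V'')$ of $G$ is of type $\III_2$, with $m$ in place of $n$.

We claim that for each $v\neq v_0$ some optimal parahoric subgroup $P''_v$ of $G''(k_v)$ lies in a $G(k_v)$-conjugate of $P_v$.

If $v$ splits, take direct sums of a fixed lattice in the second summand with varying lattices in the first. These give vertices of all types.

If $v$ is inert, scale the form so that $P_v$ is defined by a lattice of defect $j\in\{0,1\}$. Then take the sum of a lattice of defect $j$ in $V'_v$ and a self-dual lattice in $V''_v$.

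If $v$ is ramified, then $V'_v$ is hyperbolic. So $G''$ is, over $k_v$, the derived group of a Levi subgroup of $G$. Conjugate the vertex of $P_v$ into an apartment of this Levi subgroup. Then $P_v\cap G''(k_v)$ is parahoric, and its reductive quotient has the root system of the corresponding Levi subgroup of $M_v$ \cite[\S6.3]{MP}. This is $C_{m/2}$ when $M_v$ has type $C_m$, and ${}^2D_{m/2}$ when $M_v$ has type ${}^2D_m$. In both cases the intersection is optimal, and the claim is proved.

For almost all $v$ we may take $P_v''=P_v\cap G''(k_v)$, so $P''$ is a coherent optimal family. By Table~\ref{tab} its mass is $1/(q^{m/2}+1)$. Hence some vertex stabilizer in $\Lambda_{P''}$ has order divisible by $\pi$, and contains an element $\gamma$ of order $\pi$. As an element of $G(k)$, it lies in $P_v$ for almost all $v$, and in a conjugate of $P_v$ for all $v\neq v_0$. By strong approximation, a $G(k)$-conjugate of $\gamma$ lies in $\Lambda_P$. This contradicts Step~3.
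\end{proof}

Combining the two directions, we obtain the classification.

\begin{theorem}\label{tmain}
Let $n\geq21$ and $K=\F_Q((t))$. A cocompact lattice in $\PGL_n(K)$ is commensurable with a transitive lattice if and only if its triple is canonical. Thus the commensurability classes of transitive lattices are in bijection with the isomorphism classes of triples with $q^{\deg v_0}=Q$ of the following types:
\begin{enumerate}[(i)]
\item $\I$, $\II_0$, $\III_0$, if $n$ is odd;
\item $\I$, $\II_1$, $\II_2$, $\III_1$, $\III_2$, $\III_3$, if $n\equiv0\pmod4$;
\item $\I$, $\II_1$, $\II_2$, $\III_1$, $\III_2$, $\III_3$, $\III_4$, if $n\equiv2\pmod4$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{tarith}, a transitive lattice lies in some $\Gamma_P$, which is then transitive too. By Proposition~\ref{pcanon} its triple is canonical. The converse is Proposition~\ref{pexist}, and the bijection follows from Theorem~\ref{tarith}.
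\end{proof}

\begin{corollary}\label{ccount}
Let $n\geq21$, and let $\varphi$ denote Euler's function.
\begin{enumerate}[(i)]
\item All transitive lattices in $\PGL_n(\F_Q((t)))$ are of the Cartwright--Steger type $\I$ if and only if $Q=2$. In that case they form $\varphi(n)/2$ commensurability classes.
\item If $n$ is odd and $Q=p$ is an odd prime, then the transitive lattices form $(p+1)\varphi(n)/4$ commensurability classes.
\end{enumerate}
\end{corollary}

\begin{proof}
If $Q$ is prime, then $q=Q$ and $\deg v_0=1$. So $\ell$ is not constant, because $v_0$ splits. In type $\I$ we can take $k=\F_Q(x)$, with $R=\{0,\infty\}$ and $v_0$ at $x=1$. The triple is then determined by the invariant of $D$ at $0$ up to sign, which gives $\varphi(n)/2$ classes.

For any $Q$, consider geometric rational triples with $q=Q$. We can write $\ell=\F_Q(x)$ so that the places above $R$ are $0$ and $\infty$, and $w_0$ is $x=1$. Then $\bar x=c/x$ with $c\in\F_Q\setminus\{0,1\}$, and every such $c$ occurs in type $\III_0$ or $\III_2$. Such a $c$ exists exactly when $Q>2$, which proves (i).

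Let $i/n$ be the invariant of $B$ at $0$. Exchanging $0$ with $\infty$ replaces $(c,i)$ by $(c^{-1},-i)$. Exchanging the two places above $v_0$ replaces $(c,i)$ by $(c^{-1},i)$. So for odd $n$ and odd $Q=p$ there are $\frac{p-1}2\cdot\frac{\varphi(n)}2$ triples of type $\III_0$, and (ii) follows.
\end{proof}

\section{On simply transitive lattices of unitary type}\label{s5}

The proof of Proposition~\ref{pexist} gives no generators, and its lattices may have nontrivial vertex stabilizers. We end with an explicit family of simply transitive lattices, whose transitivity is proved without the volume formula. The elements $1-a\tau$ below are those of the Cartwright--Steger construction in the form given in \cite{LSV}. The new ingredient is a factorization identity which lets us make them unitary.

Let $n\geq3$ and $Q\geq3$. Put $E=\F_{Q^n}$, let $\phi$ generate $\mathrm{Gal}(E/\F_Q)$, and let $\Nm:E\to\F_Q$ be the norm. Let $\cS=E[\tau,\tau^{-1}]$ be the skew Laurent polynomial ring with $\tau a=\phi(a)\tau$. It is an Azumaya algebra over $\F_Q[x,x^{-1}]$, where $x=\tau^n$. Its ring of fractions $D$ is a division algebra over $\ell=\F_Q(x)$, ramified only at $0$ and $\infty$. We have $\Nrd(1-a\tau)=1-\Nm(a)x$ for $a\in E$.

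Identify $K$ with $\F_Q((x-1))$. The completion $\cS_1$ of $\cS$ at $x=1$ is a maximal order in $D\otimes_\ell K\cong M_n(K)$. The vertices of $X$ are the homothety classes of the right ideals $u\cS_1$, where $u\in\mathrm{GL}_n(K)$.

Fix $c\in\F_Q\setminus\{0,1\}$, and $\gamma\in E$ with $\Nm(\gamma)=c$. The rules $a^*=a$ for $a\in E$ and $\tau^*=\gamma\tau^{-1}$ define an involution of $\cS$, and hence of $D$. It is unitary, because $x^*=c/x$.

\begin{lemma}\label{lfactor}
For every $a\in E$ of norm $1$ there are $b,\delta\in E^\times$ with $\Nm(b)=1$ and
\[
(1-a\tau)^*(1-a\tau)=(1-b\tau)\,\delta^2\,(1-b\tau)^*.
\]
\end{lemma}

\begin{proof}
Put $\beta=\gamma\phi^{-1}(a^2)$. The $n$-th power of the $\F_Q$-linear map $\eta\mapsto\phi(\beta\eta)$ is multiplication by $\Nm(\beta)=c\neq1$. So there is a unique $\eta\in E$ with $\eta-\phi(\beta\eta)=1$, and clearly $\eta\neq0$. Put
\[
e=\frac{\phi^{-1}(\eta)}\eta=\frac{1+\beta\eta}\eta,\qquad b=\frac a{\phi(e)}.
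\]
Both elements have norm $1$. In particular, $e$ is a $(Q-1)$-th power. So $e=\delta^2$ for some $\delta$ if $Q$ is odd, and this is automatic if $Q$ is even. The two sides of the identity are
\[
1+\beta-a\tau-\gamma\tau^{-1}a\qquad\text{and}\qquad e+\frac{\phi(\beta)}{\phi(e)}-a\tau-\gamma\tau^{-1}a.
\]
They agree, because $\phi(\beta)/\phi(e)=\phi(\beta\eta)/\eta=(\eta-1)/\eta$.
\end{proof}

With $b$ and $\delta$ as in the lemma, define
\[
u_a=(1-a\tau)(1-\gamma\tau^{-1}b)^{-1}\delta^{-1}\in D^\times.
\]
Since $(1-b\tau)^*=1-\gamma\tau^{-1}b$, the lemma says that $u_a^*u_a=1$.

\begin{proposition}\label{psimple}
The images of the elements $u_a$, where $\Nm(a)=1$, generate a lattice in $\PGL_n(K)$ which is simply transitive on the vertices of $X$. It is not commensurable with any lattice of type $\I$.
\end{proposition}

\begin{proof}
The reduced norm of $u_a$ is a constant multiple of $y=(1-x)/(1-c/x)$. The factor $1-\gamma\tau^{-1}b$ is a unit of $\cS_1$, so $u_a\cS_1=(1-a\tau)\cS_1$ is a maximal right ideal of $\cS_1$. We have $\cS/(x-1)=\mathrm{End}_{\F_Q}(E)$, with $\tau$ acting as $\phi$. For $a=\phi(\zeta)/\zeta$, the image of $1-a\phi$ is the hyperplane $\{z:\mathrm{Tr}(\zeta z)=0\}$. Hence every maximal right ideal of $\cS_1$ has the form $u_a\cS_1$. By induction on the colength, every right ideal of finite colength is generated by a product of the $u_a$. This proves transitivity.

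Let $u$ be a word in the $u_a^{\pm1}$ which fixes the class of $\cS_1$. Then its exponent sum is $ni$ for some integer $i$. The element $z=y^{-i}u$ is a unit of $\cS_1$, and its reduced norm is constant. Since $y^*y=1$, we have $z^*=z^{-1}$. As $*$ exchanges the places $x=1$ and $x=c$, the element $z$ is also a unit at $x=c$. At all other places of $\F_Q[x,x^{-1}]$, both $y$ and the $u_a$ are units. So $z$ is a unit of $\cS$, that is, $z=e\tau^j$ with $e\in E^\times$. As $\Nrd(z)$ is constant, $j=0$. Then $z^*z=1$ gives $e=\pm1$, and $u$ is central. The action is therefore free, and in particular the group is discrete.

Finally, put $k=\F_Q(x+c/x)$ and $G=\SU(D,*)$, and let $v_0$ be the place below $x=1$. Our lattice lies in $\overline G(k)$. At the place below $0$ and $\infty$ the group $\overline G$ is anisotropic. At every other place $v\neq v_0$ the $u_a$ are units of the completion of $\cS$. So the lattice is bounded at all $v\neq v_0$ and integral at almost all of them, and it lies in some $\Gamma_P$ for the triple $(k,v_0,G)$. As $\ell$ is a field, this triple is not of type $\I$, and Theorem~\ref{tarith} applies.
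\end{proof}

\end{document}
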